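\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\def\AA{{\mathbb A}}
\def\EE{{\mathbb E}}
\def\FF{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\cO{{\mathcal O}}
\def\cX{{\mathcal X}}
\newcommand{\ceil}[1]{\lceil#1\rceil}
\newcommand{\floor}[1]{\lfloor#1\rfloor}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{notation}[subsubsection]{Notation}
\newtheorem{setting}[subsubsection]{Setting}
\numberwithin{equation}{subsection}

\begin{document}

\title[Points of bounded degree in ${\FF_q[t]}$]{Sections of fibred surfaces and sharp bounds for points of bounded degree in $\FF_q[t]$}
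\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an irreducible plane curve of degree $\delta$ has $O(\delta^2q^{\ceil{n/\delta}}+\delta^c)$ points whose coordinates are polynomials of degree less than $n$ over $\FF_q$. The constants are absolute and $q$ is any prime power. The factor $\delta^2$ is optimal, and an example shows that the second term cannot be omitted. For varieties of any dimension we remove both the factor $n^2$ and the restriction on the characteristic from a theorem of Cluckers, Forey and Loeser, and we determine its best constant for large $q$.
\end{abstract}

\maketitle

\section{Introduction}

Bombieri and Pila \cite{BP} proved that an irreducible plane curve of degree $\delta$ has $O_{\delta,\varepsilon}(H^{1/\delta+\varepsilon})$ integral points of height at most $H$, and Pila \cite{Pila} extended this to higher dimensions. Over $\FF_q[t]$, the case of curves is due to Sedunova \cite{Sed}, and bounds uniform in $q$ were first obtained by Cluckers, Forey and Loeser \cite{CFL}. These estimates and their later refinements lose at least one logarithm of the height. Our purpose is to remove this loss in every characteristic and to find the correct dependence on the degree. We state the counting results first and then describe the geometry behind them.

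\subsection{Point counting on plane curves}

Let $q$ be a prime power, $K=\FF_q(t)$, and $L$ any field containing $K$, for instance $\FF_q(\!(t)\!)$. Varieties are reduced, and the degree of an affine variety is that of its projective closure. Given $X\subseteq\AA^m_L$ and $n\geq1$, we denote by $X(\FF_q[t])_n$ the set of points of $X$ all of whose coordinates are polynomials over $\FF_q$ of degree less than $n$.

For an irreducible plane curve of degree $\delta$, the bound of \cite{CFL} is $C(\delta)n^2q^{\ceil{n/\delta}}$, provided the characteristic is large in terms of $\delta$. Vermeulen \cite[Theorem 1.2]{Ver} obtained $O_\varepsilon(\delta^7(n+\delta)q^{1+\varepsilon+(n-1)/\delta})$ in all characteristics, with better powers of $\delta$ in large characteristic. Paredes and Sasyk \cite{PS} extended this to global fields. Binyamini, Cluckers and Kato \cite{BCK} reached the quadratic dependence $C(q)\delta^2n^{O(1)}q^{n/\delta}$, at the price of a higher power of $n$. For rational points on projective curves, bounds without logarithms go back to Walsh \cite{Walsh}, see also \cite{CCDN,Ver}. In \cite{CCDN,Ver,PS} the logarithm reappears in the passage to affine curves.

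\begin{introthm}\label{thmA}
There are absolute constants $C$ and $c$ with the following property. For every prime power $q$, every $n\geq 1$ and every irreducible curve $X\subseteq\AA^2_L$ of degree $\delta$,
\[
\#X(\FF_q[t])_n\leq C\delta^2q^{\ceil{n/\delta}}+C\delta^c
\qquad\text{and}\qquad
\#X(\FF_q[t])_n\leq C\delta^5q^{\ceil{n/\delta}}.
\]
\end{introthm}

The main term of the first bound is optimal: for infinitely many $\delta$, and then for arbitrarily large $n$, there are curves with at least $\delta^2q^{\ceil{n/\delta}}$ such points. One would naturally hope that the main term alone is always an upper bound. This is false. In Section \ref{sec:ex} we construct curves with
\[
n=\delta=3q^2\qquad\text{and}\qquad\#X(\FF_q[t])_n\geq q^6 .
\]
Hence the term $C\delta^c$ is needed, with $c\geq3$, and the exponent $5$ cannot be lowered below $5/2$. We do not know the best values of these two exponents.

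\subsection{Varieties of arbitrary dimension}

In dimension $d$, the main counting theorem of \cite{CFL}, Theorem 4.1.1 there, gives $C(d,m,\delta)n^2q^{n(d-1)+\ceil{n/\delta}}$ in characteristic larger than some $N(d,m,\delta)$. We strengthen it as follows.

\begin{introthm}\label{thmB}
There are absolute constants $c,\varepsilon>0$ such that, for every prime power $q$, every $n\geq1$ and every irreducible variety $X\subseteq\AA^m_L$ of dimension $d\geq1$ and degree $\delta$,
\[
\#X(\FF_q[t])_n\leq\bigl(\delta+(2\delta)^{cd}q^{-\varepsilon}\bigr)\,q^{n(d-1)+\ceil{n/\delta}}.
\]
\end{introthm}

The leading constant $\delta$ is attained whenever $q\geq\delta$ and $\delta$ divides $n$. The bound does not depend on $m$. For $d\geq2$ and small $q$ we make no claim that the power of $\delta$ is optimal.

\subsection{The role of the genus}

The proofs treat genus zero and positive genus separately. By the genus of a curve over $K$ we mean that of its function field, which may exceed the geometric genus. In positive genus we obtain a power saving.

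\begin{introthm}\label{thmC}
There are absolute constants $C,c,\varepsilon>0$ such that, for all $q$ and $n$, every geometrically integral curve $X\subseteq\AA^2_K$ of degree $\delta$ and positive genus satisfies
\[
\#X(\FF_q[t])_n\leq\delta q+C\delta^cq^{(1-\varepsilon)(n-1)/\delta}.
\]
\end{introthm}

For rational points over $\QQ$, Ellenberg and Venkatesh \cite{EV} proved a power saving which depends on the degree. Their idea, shared with Helfgott and Venkatesh \cite{HV}, is to impose congruences first and to pack spheres afterwards, and we use it too. We also adapt Brumer's rank bound \cite{Bru}, which Gillibert, Hallouin and Levin \cite{GHL} have applied to point counting on elliptic curves.

We use neither parametrizations nor interpolation determinants. As in Mumford's gap principle \cite{Mum1}, the points are viewed as sections of a fibred surface, and the Hodge index theorem turns them into vectors of a Euclidean space. These vectors have pairwise inner products at most $(n-1)/\delta$. In positive genus they project to a spherical code in a space of controlled dimension. In genus zero we apply Gallagher's larger sieve \cite{Gal}, which plays the part of Salberger's global determinant method \cite{Sal}. The sieve loses at the places of bad reduction, and this is where the logarithm comes from. We recover the loss by showing that sections through the same blown-up point have vectors with a long common component.

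Section \ref{sec:surf} constructs the surface and the vectors. Sections \ref{sec:pos} and \ref{sec:zero} deal with positive genus and genus zero. The three theorems are deduced in Section \ref{sec:count}, and Section \ref{sec:ex} contains the examples.

\section{Sections of a fibred surface}\label{sec:surf}

\subsection{An equation of small height}

\begin{notation}
Implied constants are absolute, and $c$ denotes a positive absolute constant which may change at each occurrence. We abbreviate $X(\FF_q[t])_n$ to $X_n$ and put
\[
h=n-1,\qquad\lambda=h/\delta,\qquad\nu=\ceil{n/\delta}=\floor{\lambda}+1,\qquad B=15\delta n .
\]
Note that $\nu-\lambda\geq1/\delta$ and $B\leq15\delta^2(\lambda+1)$.
\end{notation}

A place is a closed point of $\PP^1=\PP^1_{\FF_q}$, and $\pi_k$ is the number of places of degree $k$. The finite places of degree $k$ have total degree at least $q^k/2$. We have $\pi_1=q+1$, and $q^k+1-2q^{\floor{k/2}}\leq k\pi_k\leq q^k$ for $k\geq2$. Therefore
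\begin{equation}\label{eq:places}
\sum_{k\leq j}k\pi_k\leq\Bigl(1+\frac2q\Bigr)q^j,
\qquad
\sum_{k\geq1}\Bigl(1-\frac{k\pi_k}{q^k+1}\Bigr)\leq\frac6q .
\end{equation}

The next lemma is a standard use of Siegel's lemma, compare \cite{Walsh}.

\begin{lem}\label{lem:eq}
Let $X\subseteq\AA^2_L$ be an irreducible curve of degree $\delta$ with $\#X_n>2\delta^2$. Then $X$ is defined by an absolutely irreducible $f\in\FF_q[t][x,y]$ with $\deg_tf\leq6\delta h$.
\end{lem}

\begin{proof}
Let $f$ be an equation of $X$. By B\'ezout's theorem, the polynomials of degree at most $2\delta$ vanishing on $X_n$ are the multiples of $f$. Vanishing on $X_n$ is a linear condition defined over $K$, so we may take $f$ primitive in $\FF_q[t][x,y]$. Its absolutely irreducible factors are conjugate over $K$. They all vanish on $X_n$, and are thus proportional to $f$.

There are $r=\binom{2\delta+2}{2}$ monomials of degree at most $2\delta$. On their span, vanishing on $X_n$ is equivalent to vanishing at $r-\binom{\delta+2}{2}\leq\frac34r$ suitable points of $X_n$. If we allow coefficients of degree at most $6\delta h$ in $t$, we get at most $\frac34r(8\delta h+1)$ linear equations over $\FF_q$ in $r(6\delta h+1)$ unknowns. There is a nonzero solution, and $f$ divides it in $\FF_q[t][x,y]$ by Gauss's lemma.
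\end{proof}

\subsection{From points to vectors}

We refer to \cite[Chapters 8 and 9]{Liu} for the basic theory of fibred surfaces.

\begin{setting}\label{setting}
Until the end of Section \ref{sec:zero}, $X$ and $f$ are as in Lemma \ref{lem:eq}. After exchanging the variables if necessary, $f_y\neq0$. Let $\Sigma$ be the set of $P\in X_n$ with $f_y(P)\neq0$. Then $\#X_n\leq\#\Sigma+\delta^2$, and $\deg_tf_y(P)\leq7\delta h$ for $P\in\Sigma$.

Consider the $\PP^2$-bundle over $\PP^1$ with fibre coordinates $[1:x:y]$ where $t\neq\infty$ and $[1:t^{-h}x:t^{-h}y]$ where $t\neq0$. Let $\cX$ be the closure of $X$ in it, and let $S$ be the minimal desingularization of the normalization of $\cX$. This is a smooth projective geometrically connected surface over $\FF_q$, fibred over $\PP^1$. Let $F$ be the class of a fibre over a rational point, and $g\leq\delta^2$ the arithmetic genus of the generic fibre.

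Let $D$ be the pull-back to $S$ of the divisor of the bundle on which the first coordinate vanishes. Then $D\cdot F=\delta$. A component $\Gamma$ of a fibre has $D\cdot\Gamma\geq0$, with equality only if it is contracted in $\cX$. Every $P\in\Sigma$ extends to a section of $S$, again written $P$, which is disjoint from $D$.
\end{setting}

Intersection numbers are taken over $\FF_q$. Inside the real numerical classes of divisors on $S$, form $E=F^\perp/\RR F$. By the Hodge index theorem, the negative of the intersection form makes $E$ a Euclidean space. For $P\in\Sigma$, let $a_P\in E$ be the class of $P-D/\delta$.

\begin{lem}\label{lem:vectors}
For all $P,Q\in\Sigma$ one has
\[
\ip{a_P}{a_Q}\leq\lambda-P\cdot Q,\qquad -P^2\leq B,\qquad\norm{a_P}^2\leq B .
\]
\end{lem}

\begin{proof}
The functions $1,t^h,x,y$ generate the line bundle of $D+hF$, where $F$ is the fibre at infinity. Hence $D\cdot(D+hF)\geq0$, that is, $D^2\geq-h\delta$. Since $\ip{a_P}{a_Q}=-P\cdot Q-D^2/\delta^2$, the first inequality follows.

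For the other two it suffices to show that $P^2\geq-14\delta h$. Write $P=(x_P,y_P)$ and $\Delta=f_y(P)$, and substitute
\[
x=x_P+\Delta^2\xi,\qquad y=y_P+\Delta\eta .
\]
Then $f/\Delta^2$ lies in $\FF_q[t][\xi,\eta]$ and has linear part $f_x(P)\xi+\eta$. It defines a model which is smooth along the section $\xi=\eta=0$, and $\xi$ is a local equation for that section. Do the same over $\FF_q[1/t]$ with the polynomial $t^{-7\delta h}f(t^hx',t^hy')$. The resulting coordinates are $\xi'=t^{14\delta h-3h}\xi$ and $\eta'=t^{7\delta h-2h}\eta$. The two charts glue to a surface mapping birationally to $\cX$. It is smooth along the section, which has self-intersection $3h-14\delta h$.

Compactify this surface over $\cX$ and desingularize, without changing a neighbourhood of the section. The result dominates $S$ by minimality. Contractions do not decrease self-intersection numbers, so $P^2\geq3h-14\delta h$.
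\end{proof}

\subsection{A first bound}

Suppose that $N$ vectors have squared norms at most $B'$ and pairwise inner products at most $-s<0$. Expanding the squared norm of their sum gives
\begin{equation}\label{eq:obtuse}
N\leq1+B'/s .
\end{equation}

\begin{lem}\label{lem:cong}
Let $j$ be an integer with $q^j\geq2B$. Every $\Sigma'\subseteq\Sigma$ has a subset $\Sigma''$ such that $\#\Sigma'\leq\delta(q^j+2B)\,\#\Sigma''$ and $P\cdot Q\geq j$ for all distinct $P,Q\in\Sigma''$.
\end{lem}

\begin{proof}
For each $P$, the proportion of finite places of degree $j$ dividing $f_y(P)$ is at most $Bq^{-j}\leq1/2$. So there is such a place $v$ at which $f_y(P)$ is a unit for at least $(1-Bq^{-j})\#\Sigma'$ elements of $\Sigma'$. Modulo $v$ there are at most $\delta q^j$ points with $f=0$ and $f_y\neq0$. The map $S\to\cX$ is an isomorphism over these points, so two sections through the same one have intersection number at least $j$. Take for $\Sigma''$ the largest of these classes.
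\end{proof}

\begin{prop}\label{prop:first}
One has $\#\Sigma\ll\delta^3nq^\nu+\delta^3n^2q$.
\end{prop}

\begin{proof}
Let $j\geq\nu$ be minimal with $q^j\geq2B$. By Lemmas \ref{lem:vectors} and \ref{lem:cong} and by \eqref{eq:obtuse},
\[
\#\Sigma\leq2\delta q^j\bigl(1+B/(j-\lambda)\bigr).
\]
If $j=\nu$, use $j-\lambda\geq1/\delta$. Otherwise $q^j<2Bq$ and $j-\lambda\geq1$.
\end{proof}

The factor $\delta^3n$ also occurs in the geometric counting theorem of Buggenhout, Hendel and Vermeulen \cite{BHV}. The next two sections remove the dependence on $n$.

\section{Curves of positive genus}\label{sec:pos}

\subsection{A bound for spherical codes}

We need a bound of Kabatiansky--Levenshtein type \cite{KL} in which only a projection of the code has controlled dimension.

\begin{lem}\label{lem:code}
Let $a_1,\dots,a_N$ be vectors of a Euclidean space, and let $u_1,\dots,u_N$ be their orthogonal projections to a subspace of dimension $\rho$. Suppose that $B',\tau,R>0$ satisfy
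\[
\norm{a_i}^2\leq B',\qquad\ip{a_i}{a_j}\leq\tau,\qquad\norm{u_i-u_j}^2\geq R\qquad(i\neq j).
\]
Then $N\leq(2+B'/\tau)^c\,(2+R/\tau)^{c\rho\tau^2/R^2}$.
\end{lem}

\begin{proof}
At most one index has $\norm{u_i}^2<R/4$. If at least two indices have $\norm{u_i}^2<100\tau$, then $R\leq400\tau$, and a comparison of volumes bounds their number by $(1+20\sqrt{\tau/R})^\rho\leq2^{c\rho\tau^2/R^2}$. The other indices fall into $O(\log(2+B'/\tau))$ classes of the form
\[
z\tau\leq\norm{u_i}^2\leq2z\tau,\qquad\max(100,R/4\tau)\leq z\leq B'/\tau .
\]
Fix a class with $N'\geq1$ elements. Write $\EE$ for the average over all pairs $(i,j)$ in it, the diagonal included. Put $x=\ip{u_i}{u_j}$ and $x'=\ip{a_i-u_i}{a_j-u_j}$. Entrywise products of positive semidefinite matrices are positive semidefinite, so
\begin{equation}\label{eq:schur}
\EE[x^l]\geq0\quad\text{and}\quad\EE[x^lx']\geq0\qquad(l\geq0).
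\end{equation}

Let $k=\ceil{200\rho/z^2}$. The matrix $(x^k)$ has trace at least $N'(z\tau)^k$ and rank at most $\binom{\rho+k-1}{k}\leq(e(1+\rho/k))^k$. The Cauchy--Schwarz inequality for its eigenvalues gives Welch's bound \cite{Welch}
\[
\EE[x^{2k}]\geq\Bigl(\frac{z^2\tau^2}{e(1+\rho/k)}\Bigr)^k\geq(2e\tau)^{2k},
\]
where we used $4e^3(1+z^2/200)\leq z^2$. By \eqref{eq:schur}, the polynomial $\Phi(y)=\EE[(1+yx)^{2k}]$ has nonnegative coefficients. Also $\Phi(0)=1$ and $\Phi(1/2\tau)\geq e^{2k}$. The mean value theorem for $\log\Phi$ provides $y\in(0,1/2\tau)$ with $\Phi'(y)\geq4k\tau\Phi(y)$.

Set $W=(1+yx)^{2k}$. Using \eqref{eq:schur} again,
\[
\EE[(x+x')W]\geq\EE[x(1+yx)^{2k-1}]=\Phi'(y)/2k\geq2\tau\Phi(y).
\]
On the other hand $W\geq0$, and $x+x'\leq\tau$ off the diagonal, so
\[
\EE[(x+x')W]\leq\tau\Phi(y)+B'(1+z)^{2k}/N' .
\]
Since $\Phi(y)\geq1$, we get $N'\leq(B'/\tau)(1+z)^{2+400\rho/z^2}$. The lemma follows because $z^{-2}\log(1+z)$ is decreasing and $z\geq R/4\tau$.
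\end{proof}

\subsection{The minimal model}

Assume in the rest of this section that $g\geq1$. Let $S\to S_0$ be the contraction to the minimal regular model over $\PP^1$. It stays relatively minimal over $\overline\FF_q$, see \cite[Section 9.3]{Liu}. We do not assume that the generic fibre is smooth. Put $\omega=K_{S_0}+2F$. By adjunction, $\omega\cdot F=2g-2$, and $\omega\cdot\Gamma=-\Gamma^2$ for every section $\Gamma$.

Let $b_i$ be the $\ell$-adic Betti numbers of $S_0$. The Albanese map contracts a section, so the image of a general fibre generates the Albanese variety. Hence $b_1\leq2g$.

\begin{lem}\label{lem:minimal}
\leavevmode
\begin{enumerate}
\item The class $\omega$ is nef.
\item Distinct sections of $S_0$ with self-intersection $0$ are disjoint.
\item If $S_0$ has $2g-1$ sections with self-intersection $-M\leq-1$, then $b_2\leq24gM$.
\end{enumerate}
\end{lem}

\begin{proof}
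We work over $\overline\FF_q$.

(1) By the cone theorem for surfaces \cite[Chapter III]{Kol}, the closed cone of curves is generated by classes on which $K_{S_0}$ is nonnegative, by $(-1)$-curves, and by fibres of $\PP^1$-bundle structures. A curve $\Gamma$ of one of the last two kinds has $K_{S_0}\cdot\Gamma\geq-2$, so it suffices to see that $F\cdot\Gamma>0$. For a $(-1)$-curve this is relative minimality. In the other case $\Gamma^2=0$, and $F\cdot\Gamma=0$ would make $\Gamma$ proportional to $F$. This is impossible since $K_{S_0}\cdot F\geq0$.

(2) Suppose that two such sections $\Gamma,\Gamma'$ meet. Then $(\Gamma+\Gamma')^2>0$, $\omega\cdot(\Gamma+\Gamma')=0$ and $\omega^2\geq0$, so $\omega$ is numerically trivial by the Hodge index theorem. Thus $K_{S_0}\equiv-2F$ is not nef and there is no $(-1)$-curve. It follows that $S_0$ is a $\PP^1$-bundle and has Picard number $2$. Then $\Gamma-\Gamma'$ is proportional to $F$, contradicting $(\Gamma-\Gamma')^2<0$.

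(3) The canonical bundle has degree $2g-2$ on the generic fibre, so a $2$-form vanishing on the $2g-1$ sections is zero. It has degree $M-2$ on each of them, whence $p_g\leq(2g-1)(M-1)$. Moreover $K_{S_0}^2=\omega^2-8(g-1)\geq-8(g-1)$. Noether's formula gives
\[
b_2=12\chi(\cO_{S_0})-K_{S_0}^2-2+2b_1\leq24g(M-1)+12g+2\leq24gM.\qedhere
\]
\end{proof}

Define $E_0$ from $S_0$ in the same way as $E$ from $S$. Pull-back identifies $E_0$ with a subspace of $E$, and push-forward is the orthogonal projection onto it. For a place $v$, let $E_v\subseteq E_0$ be spanned by the components of the fibre over $v$. These subspaces are mutually orthogonal, and $\dim E_v$ is one less than the number of components. Counting components over $\overline\FF_q$ gives
\begin{equation}\label{eq:vertical}
\sum_v\deg v\cdot\dim E_v\leq b_2 .
\end{equation}
The following lemma adapts Brumer's argument \cite{Bru}.

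\begin{lem}\label{lem:rank}
For an integer $J\geq0$, let $E^{(J)}$ be the orthogonal complement in $E_0$ of the $E_v$ with $\deg v\leq J$. Then
\[
\dim E^{(J)}\ll\frac{b_2+gq^{J/2}}{J+1}.
\]
\end{lem}

\begin{proof}
By \eqref{eq:vertical}, the places of degree greater than $J$ contribute at most $b_2/(J+1)$. It remains to bound the codimension $r$ of $\bigoplus_vE_v$ in $E_0$. Let $H=H^2(S_{0,\overline\FF_q},\QQ_\ell(1))$, and let $T\subseteq H$ be spanned by a section and the components of all geometric fibres. The cycle class map shows that $1$ is an eigenvalue of Frobenius on $H/T$ with multiplicity at least $r$. All eigenvalues $\alpha$ on $H/T$ have absolute value $1$ by Deligne's theorem \cite{Del}.

We count $S_0(\FF_{q^i})$ in two ways. Write $\operatorname{Tr}_i$ for the trace of the $i$-th power of Frobenius. Since $b_1=b_3\leq2g$, the Lefschetz formula gives
\[
\#S_0(\FF_{q^i})=1+q^{2i}+q^i\operatorname{Tr}_i(H)+O(gq^{3i/2}).
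\]
Now let $F_s$ be the fibre over $s\in\PP^1(\FF_{q^i})$, and let $m_s$ be the number of its geometric components defined over $\FF_{q^i}$. As there is a section, $h^0(\cO_{F_s})=1$, see \cite[Section 9.1]{Liu}. So the Picard scheme of $F_s$ has dimension $g$, and the first Betti number of $F_s$ is at most $2g$. Hence $\#F_s(\FF_{q^i})=1+m_sq^i+O(gq^{i/2})$. Summing over $s$ and using $\operatorname{Tr}_i(T)=2+\sum_s(m_s-1)$, we find $\sum_\alpha\alpha^i\ll gq^{i/2}$. Therefore
\[
(J+1)r\leq\frac1{J+1}\sum_\alpha\Bigl|\sum_{i=0}^J\alpha^i\Bigr|^2
\leq b_2+2\sum_{i=1}^J\Bigl|\sum_\alpha\alpha^i\Bigr|\ll b_2+gq^{J/2}.\qedhere
\]
\end{proof}

\subsection{The power saving}

For $P\in\Sigma$, let $P_0$ be its image in $S_0$. Then $P_0\cdot Q_0\geq P\cdot Q$ for all $P,Q$. By Lemmas \ref{lem:vectors} and \ref{lem:minimal}, $\Sigma$ is the union of the sets
\[
\Sigma_M=\{P\in\Sigma\mid P_0^2=-M\},\qquad0\leq M\leq B .
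\]

\begin{prop}\label{prop:pack}
Let $1\leq M\leq B$, $0\leq j\leq B$ and $\tau\geq1/g$. Let $Z$ be a $\QQ$-divisor on $S_0$ with $Z\cdot F=1$. Let $\Sigma'\subseteq\Sigma_M$, and for $P\in\Sigma'$ let $a'_P\in E$ be a vector whose projection to $E_0$ is the class of $P_0-Z$. Assume that
\[
\norm{a'_P}^2\leq2B,\qquad\ip{a'_P}{a'_Q}\leq\tau,\qquad P_0\cdot Q_0\geq j\qquad(P\neq Q).
\]
Put $\kappa=g\tau^2/(M+j)$. Then, for an absolute constant $c_0\geq1$, one has $\#\Sigma'\leq B^{c_0(1+\kappa)}$. If $\tau\geq1$, one also has $\#\Sigma'\leq B^{c_0}q^{c_0\kappa}$.
\end{prop}

\begin{proof}
Put $R=M+j$. We may assume that $\#\Sigma'\geq2g-1$, so that $b_2\leq24gR$. For $P\neq Q$,
\[
\norm{P_0-Q_0}^2=2M+2P_0\cdot Q_0\geq2R .
\]
The first bound is Lemma \ref{lem:code} applied to the subspace $E_0$.

Assume that $\tau\geq1$. The projection $u_{P,v}$ of $a'_P$ to $E_v$ depends only on the component of the fibre over $v$ that $P_0$ meets. Consider a component for which this projection $u$ satisfies $\norm{u}^2>2\tau$. For the sections meeting it, the vectors $a'_P-u$ have pairwise inner products less than $-\tau$. By \eqref{eq:obtuse} there are at most $1+2B$ such sections. The reducible fibres have at most $2b_2$ components in all. So, after discarding at most $B^c$ sections, we have $\norm{u_{P,v}}^2\leq2\tau$ for all $P$ and $v$.

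Let $J$ be the largest positive integer with $16\tau q^J\leq R$, or $J=0$ if there is none. There are at most $2q^J$ places of degree at most $J$, and none if $J=0$. Each contributes at most $8\tau$ to $\norm{P_0-Q_0}^2$. Thus the projections of the $a'_P$ to $E^{(J)}$ are at squared distance at least $R$ from each other. Since $q^J\leq R$, Lemma \ref{lem:rank} gives $\dim E^{(J)}\ll gR/(J+1)$. Finally $2+R/\tau\leq17q^{J+1}\leq q^{6(J+1)}$. The second bound is now Lemma \ref{lem:code} applied to $E^{(J)}$.
\end{proof}

\begin{thm}\label{thm:pos}
There is an absolute $\varepsilon>0$ such that $\#\Sigma\leq\delta q+B^cq^{(1-\varepsilon)\lambda}$ whenever $g\geq1$.
\end{thm}

\begin{proof}
The sections in $\Sigma_0$ are pairwise disjoint by Lemma \ref{lem:minimal}. Apply Lemma \ref{lem:cong} with the least admissible $j$, for which $q^j\leq\max(q,4B^2)$. This gives $\#\Sigma_0\leq\delta q+B^c$. It now suffices to bound each $\#\Sigma_M$ with $M\geq1$ by $B^cq^{(1-\varepsilon)\lambda}$.

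Suppose first that $g\geq2$ and $M\leq(g-1)(\lambda+1)/8c_0$. Take $a'_P=P_0-\omega/(2g-2)$. Since $\omega^2\geq0$,
\[
\ip{a'_P}{a'_Q}\leq\frac{M}{g-1}-P_0\cdot Q_0 .
\]
So Proposition \ref{prop:pack} applies to $\Sigma_M$ with $j=0$ and $\tau=M/(g-1)$, and $\kappa\leq2\tau$. If $\tau\leq2$, its first bound gives $B^c$. Otherwise $\lambda\geq1$ and $c_0\kappa\leq\lambda/2$, and its second bound gives $B^cq^{\lambda/2}$.

In the remaining cases put $j=\floor{(1-\eta)\lambda}$, where $0<\eta\leq1/2$ is to be chosen. Then $M+j\gg g(\lambda+1)$; for $g=1$ this holds because $M\geq1$. If $j\geq1$ and $q^j<2B$, then $\nu\leq5j$, and Proposition \ref{prop:first} gives $\#\Sigma\leq B^c$. Otherwise there is $\Sigma'\subseteq\Sigma_M$ with $\#\Sigma_M\leq2\delta q^j\#\Sigma'$ on which $P\cdot Q\geq j$ for $P\neq Q$. This is trivial for $j=0$ and is Lemma \ref{lem:cong} for $q^j\geq2B$.

Apply Proposition \ref{prop:pack} to $\Sigma'$ with $a'_P=a_P$ and $\tau=1+\eta\lambda\geq\lambda-j$. Here $\kappa\ll1+\eta^2\lambda$. Using the first bound if $\eta^2\lambda\leq1$ and the second otherwise, we get $\#\Sigma'\leq B^cq^{c_1\eta^2\lambda}$, with $c_1\geq1$ independent of $\eta$. The choice $\eta=1/2c_1$ gives $\#\Sigma_M\leq B^cq^{(1-\eta/2)\lambda}$.
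\end{proof}

\section{Curves of genus zero}\label{sec:zero}

\subsection{Marked points}

Throughout this section $g=0$. We first check that $S$ contracts over $\FF_q$ to a $\PP^1$-bundle over $\PP^1$. Fix a section. Since $K_S\cdot F=-2$, the $(-1)$-curves of a reducible geometric fibre have total multiplicity at least $2$, so one of them misses the section. Its conjugates also miss the section. They are pairwise disjoint, because two $(-1)$-curves which meet support a whole fibre. We can therefore contract them together and repeat.

Among all such contractions $\psi:S\to S_1$, choose one for which the integer $(\psi_*D)^2\geq D^2$ is minimal. Let $v$ be a place and $w$ a point of the fibre of $S_1$ over $v$, rational over the residue field of $v$. We call $w$ \emph{marked} if $\psi$ is not an isomorphism over it. In that case $\psi$ factors through the blow-up of $w$. Let $G_w$ be the pull-back to $S$ of the exceptional curve, and define $\theta_w$ by
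\[
D\cdot G_w=\theta_w\,\delta\deg w .
\]

\begin{lem}\label{lem:marked}
One has $1/\delta\leq\theta_w\leq1/2$, and the $\theta_w$ over a given place have sum at most $1$. In particular there are at most $\delta$ marked points over each place.
\end{lem}

\begin{proof}
The support of $G_w$ contains an exceptional curve of the first kind. By the minimality of $S$, this curve is not contracted in $\cX$. So $D\cdot G_w$ is a positive multiple of $\deg w$. The fibre over $v$ minus the sum of the $G_w$ over $v$ is effective, which bounds the sum of the $\theta_w$.

In the blow-up of $S_1$ at $w$, the fibre over $v$ has two components, and contracting either one gives a $\PP^1$-bundle. These contractions raise the self-intersection of the image of $D$ by $\theta_w^2\delta^2\deg w$ and $(1-\theta_w)^2\delta^2\deg w$ respectively. The first one gives $S_1$, so $\theta_w\leq1-\theta_w$ by the choice of $\psi$.
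\end{proof}

We say that $P\in\Sigma$ passes through $w$ if $\psi(P)$ does, and then that the place below $w$ is \emph{marked for} $P$. The classes $G_w\in E$ are mutually orthogonal, and $\norm{G_w}^2=\deg w$. If $P$ passes through $w$, then
\begin{equation}\label{eq:gain}
\ip{a_P}{G_w}=-(1-\theta_w)\deg w .
\end{equation}
So all these $a_P$ have the same component along $G_w$, of squared length $(1-\theta_w)^2\deg w$. Since $\norm{a_P}^2\leq B$, we deduce that
\begin{equation}\label{eq:few}
\sum_{v\text{ marked for }P}\deg v\leq4B .
\end{equation}

\subsection{The larger sieve}

Let $\beta_k(P)$ be the proportion of the places of degree $k$ that are marked for $P$. For a set $I$ of marked points over distinct places, put
\[
\lambda_I=\lambda-\sum_{w\in I}(1-\theta_w)^2\deg w .
\]

\begin{lem}\label{lem:sieve}
Let $i\geq0$ be an integer. Let $\Sigma'\subseteq\Sigma$ consist of sections $P$ which pass through every point of $I$ and satisfy $\sum_{k>i}\beta_k(P)\leq\beta$.
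\begin{enumerate}
\item If $j\geq i$ is an integer with $s=j-i-\lambda_I-2\beta-6/q>0$, then
\[
\#\Sigma'\leq\frac{(1+2/q)q^j+B}{s}.
\]
The term involving $q^j$ may be omitted when $j=i$.
\item One has $\#\Sigma'\ll q^{i+1+\lambda_I+2\beta}+qB$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $N=\#\Sigma'$. By Lemma \ref{lem:vectors} and \eqref{eq:gain},
\[
\sum_{P,Q\in\Sigma'}P\cdot Q\leq N^2\lambda-\Bigl\lVert\sum_{P\in\Sigma'}a_P\Bigr\rVert^2\leq N^2\lambda_I .
\]
The diagonal terms add up to at least $-NB$. Let $v$ be a place of degree $k$, with $i<k\leq j$, which is marked for $\epsilon_vN$ of the sections. The other sections are distributed among at most $q^k+1$ points over which $\psi$ is an isomorphism. By Cauchy--Schwarz, at least $N^2(1-2\epsilon_v)/(q^k+1)-N$ ordered pairs of distinct sections meet over $v$, and each pair contributes at least $k$. Since $k\pi_k\leq q^k+1$, the sum of $k\epsilon_v/(q^k+1)$ over these places is at most $\beta$. By \eqref{eq:places},
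\[
N^2\lambda_I\geq N^2\Bigl(j-i-\frac6q-2\beta\Bigr)-N\sum_{i<k\leq j}k\pi_k-NB,
\]
and (1) follows.

(2) Take $j\geq i$ minimal with $s\geq1/q$. If $j=i$, then $N\leq qB$. Otherwise $1/q\leq s\leq1+1/q$. On this interval $q^s/s\ll q$ by convexity, and $q^j=q^{i+\lambda_I+2\beta+6/q+s}$.
\end{proof}

\subsection{Sections with many marked places}

Let $A$ be a sufficiently large absolute constant, and let $i_0\geq0$ be the largest integer with $q^{i_0}\leq A\delta$. Put
\[
\sigma_k=\delta q^{-k}+4q^{-k/4},\qquad\gamma_i=\sum_{k>i}\sigma_k^{1/2}.
\]
Then
\begin{equation}\label{eq:gamma}
\gamma_i\ll(\delta q^{-i-1})^{1/2}+q^{-(i+1)/8},
\end{equation}
so we may assume that $\gamma_{i_0}\leq1/32$. For each place $v$ of degree $k$,
\begin{equation}\label{eq:kraft}
\sum_{w\text{ marked over }v}q^{-k(1-\theta_w)^2}\leq\sigma_k .
\end{equation}
Indeed, by Lemma \ref{lem:marked} it is enough to bound each term by $q^{-k}+4\theta_wq^{-k/4}$. This is clear if $\theta_w\geq1/4$. If $\theta_w\leq1/4$, it follows from the convexity of $\theta\mapsto q^{-k(1-2\theta)}$.

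Let $\Sigma^*$ be the set of $P\in\Sigma$ with $\beta_k(P)\leq\sigma_k^{1/2}$ for all $k>i_0$.

\begin{lem}\label{lem:discard}
One has $\#(\Sigma\setminus\Sigma^*)\ll\delta^2q^\lambda+B^c$. If $q\geq\delta^2$, then $\#(\Sigma\setminus\Sigma^*)\ll q^{\lambda-1}+B^c$.
\end{lem}

\begin{proof}
For $i>i_0$, let $\Sigma^{(i)}$ be the set of $P$ for which $i$ is the largest index with $\beta_i(P)>\sigma_i^{1/2}$. Such a $P$ has more than $\sigma_i^{1/2}\pi_i\geq q^{7i/8}/i$ marked places of degree $i$. This number is at least $48$ because $q^i>A$. By \eqref{eq:few}, $\Sigma^{(i)}$ is empty unless $q^{7i/8}\leq4B$.

Consider the ordered $24$-tuples $I$ of marked points over distinct places of degree $i$. There are at most $(\delta\pi_i)^{24}$ of them, and $\sum_Iq^{\lambda_I}\leq(\sigma_i\pi_i)^{24}q^\lambda$ by \eqref{eq:kraft}. Each element of $\Sigma^{(i)}$ passes through at least $(\sigma_i^{1/2}\pi_i/2)^{24}$ tuples. For each $I$, apply Lemma \ref{lem:sieve}(2) with $\beta=\gamma_i$ to the elements of $\Sigma^{(i)}$ passing through $I$. Since $q^i>\delta$, \eqref{eq:gamma} gives $\gamma_i\ll q^{-1/8}$, so $q^{2\gamma_i}\ll1$. Summing over $I$, we obtain
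\[
\#\Sigma^{(i)}\ll\sigma_i^{12}q^{i+1+\lambda}+\delta^{24}\sigma_i^{-12}qB
\ll(\delta^{12}q^{-10i}+q^{-i})q^\lambda+B^c .
\]
Both claims follow by summing over the $O(\log B)$ relevant values of $i$, all of which satisfy $q^i>\delta$.
\end{proof}

\begin{thm}\label{thm:zero}
If $g=0$, then $\#\Sigma\ll\delta^2q^\nu+B^c$. Moreover, there is an absolute constant $c_2$ such that, for $q\geq(2\delta)^{c_2}$,
\[
\#\Sigma\leq\delta q^\nu+O(\delta^2q^{\nu-1/8}+B^c).
\]
\end{thm}

\begin{proof}
By Lemma \ref{lem:discard} it suffices to prove both bounds for $\Sigma^*$. Put $\beta=\gamma_{i_0}\leq1/32$.

Assume first that $q\leq A\delta^2$, and let $q_0=q^{i_0+1}$. Then $q_0\leq A^2\delta^2$, and Lemma \ref{lem:sieve}(2) with $I=\emptyset$ gives $\#\Sigma^*\ll q_0q^{2\beta}q^\lambda+B^c$. If $q_0\leq\delta^{3/2}$, then $q_0q^{2\beta}\leq q_0^{17/16}\leq\delta^2$. Otherwise \eqref{eq:gamma} gives $\beta\ll q^{-1/8}$, so $q^{2\beta}\ll1$. In both cases $\#\Sigma^*\ll\delta^2q^\lambda+B^c$.

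Assume now that $q>A\delta^2$, so that $i_0=0$ and $\beta\ll q^{-1/8}$. We use Lemma \ref{lem:sieve}(1) with $i=0$. For the sections with $\sum_k\beta_k(P)\leq1/8\delta$, take $I=\emptyset$ and $j=\nu$. Then $s\geq1/2\delta$, so there are $O(\delta(q^\nu+B))$ of them.

Let $N'$ be the number of the other sections in $\Sigma^*$, and $N_w$ the number of sections in $\Sigma^*$ through a marked point $w$. By \eqref{eq:few},
\[
\frac{N'}{8\delta}\leq\sum_{P\in\Sigma^*}\sum_k\beta_k(P)=\sum_{k\leq4B}\frac1{\pi_k}\sum_{\deg w=k}N_w .
\]
If $\deg w=k$, then $\lambda_{\{w\}}<\nu-k/4$. The choice $j=\max(0,\nu-\floor{(k-1)/4})$ gives $s\geq1/4-2\beta-6/q\geq1/8$. Hence
\[
N_w\ll q^{\nu-\floor{(k-1)/4}}+B .
\]
There are at most $\delta\pi_k$ marked points of degree $k$, so $N'\ll\delta^2(q^\nu+B^2)$. This proves the first bound.

For the second, apply Lemma \ref{lem:sieve}(1) to all of $\Sigma^*$, with $I=\emptyset$ and $j=\nu$. Then $s\geq1/\delta-O(q^{-1/8})$. If $c_2$ is large enough, this gives $1/s\leq\delta+O(\delta^2q^{-1/8})$.
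\end{proof}

\section{Points of bounded degree}\label{sec:count}

\subsection{Plane curves}

The theorems are trivial for plane curves with $\#X_n\leq2\delta^2$, so we may work in Setting \ref{setting}. Since $B\leq15\delta^2(\lambda+1)$, for fixed $c,\eta>0$ we have
\begin{equation}\label{eq:absorb}
B^c\ll\delta^{2c}q^{\eta\lambda}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thmC}]
Combine Theorem \ref{thm:pos} with \eqref{eq:absorb} for $\eta=\varepsilon/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Theorems \ref{thm:pos} and \ref{thm:zero}, together with \eqref{eq:absorb}, give
\[
\#X_n\ll\delta^2q^\nu+\delta^cq^{(1-\varepsilon)\lambda}
\]
in every genus, for some absolute $\varepsilon>0$. If $q^{\varepsilon\lambda}\geq\delta^c$, the last term is at most $q^\lambda$. Otherwise it is at most $\delta^{c/\varepsilon}$. This is the first inequality.

The second follows from it when $q^\nu\geq\delta^c$. Otherwise $\nu\ll\delta$, and Proposition \ref{prop:first} gives $\#X_n\ll\delta^4\nu q^\nu+\delta^5\nu^2q\ll\delta^5q^\nu$.
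\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB} for $m=2$ and $d=1$]
If $g\geq1$, use Theorem \ref{thmC} and $(1-\varepsilon)\lambda\leq\nu-\varepsilon$. If $g=0$ and $q\geq(2\delta)^{c_2}$, use Theorem \ref{thm:zero} and \eqref{eq:absorb} with $\eta=1/2$. If $q<(2\delta)^{c_2}$, use the second inequality of Theorem \ref{thmA}.
\end{proof}

\subsection{Higher dimensions}

We project and slice, as in \cite{Pila,CFL}, and keep track of the degrees involved. We use three facts.
\begin{enumerate}
\item A variety $Y$ of pure dimension $d'$ has $\#Y_n\leq\deg(Y)q^{nd'}$. This follows by induction, slicing each geometric component by a nonconstant coordinate.
\item Over an algebraically closed field, an irreducible variety of degree at most $\delta$ is the zero set of polynomials of degree at most $\delta$ which generate its ideal at the generic point. One takes the equations of cones over it, as in \cite[proof of Theorem 1]{Mum2}.
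\item For $\delta\geq2$ there are integer polynomials of degree at most $12\delta^6$ in the coefficients of a polynomial $f(x,y)$ of degree at most $\delta$, with the following property. Over any field, $f$ is absolutely irreducible of degree $\delta$ if and only if one of them does not vanish at $f$ \cite[Theorem 7]{Kal}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thmB}]
By (1) we may assume that $\delta\geq2$. By (1) and B\'ezout's theorem, a polynomial of degree $k$ over $L$ which does not vanish on $X$ has at most $k\delta q^{n(d-1)}$ zeros in $X_n$. So we may also assume that every polynomial of degree at most $\delta$ vanishing on $X_n$ lies in the ideal of $X$. This persists over $\overline L$, by linearity. Every geometric component of $X$ contains $X_n$, so (2) shows that $X$ is geometrically integral.

Let $\operatorname{Ch}$ be the Chow form of the closure of $X$ in $\PP^m$, where $x_0=0$ is the hyperplane at infinity. For a tuple $l=(l_1,\dots,l_{d+1})$ of linear forms in $x_1,\dots,x_m$, put
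\[
f_l(z_1,\dots,z_{d+1})=\operatorname{Ch}(l_1-z_1x_0,\dots,l_{d+1}-z_{d+1}x_0).
\]
This has degree at most $\delta$ in $z$ and in each $l_i$. If $\operatorname{Ch}(l_1,\dots,l_d,x_0)\neq0$, then $(l_1,\dots,l_d):X\to\AA^d$ is finite and surjective, and $f_l$ is an equation of degree $\delta$ for the cycle $l_*X$.

Write $z'=(z_1,\dots,z_{d-1})$. A generic $l$ maps $X$ birationally onto its image. So, by Bertini's theorem, $f_l(z',\cdot,\cdot)$ is absolutely irreducible of degree $\delta$ for generic $l$ and $z'$. Evaluate at it one of the polynomials in (3) that does not vanish there, and multiply by $\operatorname{Ch}(l_1,\dots,l_d,x_0)$. We obtain a nonzero polynomial $\Psi(l,z')$, of degree at most $13\delta^7$ in $z'$ and in each $l_i$.

Let $r\geq0$ be minimal with $q^{r+1}>13\delta^7$. We can choose $l$ with coefficients in $\FF_q[t]$ of degree at most $r$ such that $\Psi(l,\cdot)\neq0$. Then $f_l$ is absolutely irreducible. Hence $l$ is finite and birational from $X$ onto $\{f_l=0\}$, and it is injective over the smooth locus. Let $f'$ be a nonzero partial derivative of $f_l$. The pull-back of $\Psi(l,z')f'(z)$ does not vanish on $X$, so it has at most $14\delta^8q^{n(d-1)}$ zeros in $X_n$.

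The remaining points of $X_n$ map injectively to points of degree less than $n+r$. These lie on at most $q^{(n+r)(d-1)}$ irreducible plane curves $f_l(z',\cdot,\cdot)=0$ of degree $\delta$. If $r=0$, the theorem follows from the case of plane curves. Otherwise $q\leq q^r\leq13\delta^7$, and Theorem \ref{thmA} gives
\[
\#X_n\ll\delta^8q^{n(d-1)}+\delta^5q^{rd}q^{n(d-1)+\nu}\leq(2\delta)^{cd}q^{n(d-1)+\nu-1}.\qedhere
\]
\end{proof}

\section{Lower bounds}\label{sec:ex}

\subsection{The main terms}

\begin{prop}
Let $\nu\geq1$ and $n=\delta\nu$.
\begin{enumerate}
\item For all $d\geq1$ and $q\geq\delta$, some irreducible hypersurface $X\subseteq\AA^{d+1}_K$ of degree $\delta$ has $\#X_n\geq\delta q^{n(d-1)+\nu}$.
\item For $\delta=q\geq3$, some irreducible curve $X\subseteq\AA^2_K$ of degree $\delta$ has $\#X_n\geq\delta^2q^\nu$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) For $\delta=1$ take a coordinate hyperplane. For $\delta\geq2$, choose distinct $\alpha_1,\dots,\alpha_\delta\in\FF_q$ and consider the curve $ty=\prod_i(x-\alpha_i)$. Every $x\in\FF_q[t]$ of degree at most $\nu$ whose constant term is one of the $\alpha_i$ gives a point of degree less than $n$. Now take the product with $\AA^{d-1}$.

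(2) Let $a\in\FF_q[t]$ be monic and irreducible of degree $\nu+1$, and consider the curve
\[
(t^q-t)y=x^q-a^{q-1}x .
\]
For every $x\in\FF_q[t]$ of degree at most $\nu+1$, the right side vanishes on $\FF_q$ and has degree less than $q(\nu+1)$. This gives $q^{\nu+2}$ points of degree less than $n$.
\end{proof}

\subsection{The additional term}

Curves given by additive polynomials are a known source of many rational points in positive characteristic, see Abramovich and Voloch \cite{AV}. The next example is of this kind up to a change of variables, and its points have very small height.

\begin{prop}
For every prime power $q\geq3$ there is a geometrically integral curve $X\subseteq\AA^2_K$ of degree $\delta=3q^2$ such that, for $n=\delta$,
\[
\#X_n\geq q^6=\delta^3/27=(\delta/3)^{5/2}q^{\ceil{n/\delta}} .
\]
\end{prop}

\begin{proof}
Put $t_i=t^{q^i}$. There are $q^6$ symmetric polynomials $\Phi\in\FF_q[T_1,T_2]$ of degree at most $2$ in each variable. To each of them attach
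\[
u=\Phi(t_0,t_2),\qquad y=\Phi(t_0,t_1).
\]
Note that $u$ determines $\Phi$. The polynomial $\Phi(t_2,T)$ has degree at most $2$, and its values at $t_0,t_1,t_3,t_4$ are $u,y^q,y^{q^2},u^{q^2}$. Its third divided difference at these points vanishes, that is,
\[
G(u,y):=\mu_0u+\mu_1y^q+\mu_3y^{q^2}+\mu_4u^{q^2}=0,
\qquad
\mu_i=\prod_{\substack{j\in\{0,1,3,4\}\\ j\neq i}}\frac1{t_i-t_j}.
\]

We check that $G$ is absolutely irreducible. Put
\[
\alpha_1=(\mu_3/\mu_4)^{1/q^2},\qquad\alpha_2=(\mu_4/\mu_1)^{1/q},\qquad\alpha_3=(\mu_0\alpha_1\alpha_2/\mu_1)^{1/q}.
\]
In the coordinates $u_1=u+\alpha_1y$ and $y_1=y+\alpha_2u_1^q+\alpha_3u_1$,
\[
G=\mu_1y_1^q-\mu_0\alpha_1y_1+\mu_0(1+\alpha_1\alpha_3)u_1 .
\]
The polynomials $1/\mu_0$ and $1/\mu_1$ have degree $q^4+q^3+q$, while $1/\mu_3$ and $1/\mu_4$ have degrees $q^4+2q^3$ and $3q^4$. It follows that $\alpha_1\alpha_3$ has degree $(q-1)^2/q\neq0$ in $t$. So the coefficient of $u_1$ is nonzero, and $G$ is irreducible over $\overline K$.

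Let $X$ be the curve $G(x-y^3,y)=0$. It is geometrically integral of degree $3q^2$. It contains the $q^6$ points $(u+y^3,y)$, whose coordinates have degree at most $\max(2q^2+2,6q+6)<3q^2$.
\end{proof}

\end{document}
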